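# Real morsifications of the same singularity have mutation equivalent quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two real morsifications of plane curve singularities of the same complex topological type have mutation equivalent quivers. This is the implication from topology to combinatorics in the main conjecture of Fomin, Pylyavskyy, Shustin and Thurston, previously known under extra hypotheses on the divides. We view a divide as one half of a symmetric link and show that this link is automatically in bridge position. We then extract a symmetric front, and recognize the quiver in a cluster torus of the variety of flags carried by the front.

## 1. Introduction

Real morsifications were introduced by A'Campo [AC75] and Gusein-Zade [GZ74] in order to read the monodromy of a plane curve singularity from a picture in the real plane. Fomin, Pylyavskyy, Shustin and Thurston [FPST22] attached a quiver to such a picture and conjectured that its mutation class is a complete topological invariant of the singularity. In this paper we prove that it is an invariant. We begin with the definitions.

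Let $C=\{f=0\}$ be a reduced singular curve germ at $0\in\mathbb C^2$, with $f$ real. A *real morsification* is a real nodal deformation $C_t=\{f_t=0\}$ such that, for small $t>0$, all critical points of $f_t$ in a Milnor ball are real and nondegenerate, and those lying on $C_t$ are exactly the saddles. The real locus $D$ of $C_t$ is the *divide* of the morsification. For existence results see [AC75, GZ74, LS18, PC26].

**Definition 1.1.** The quiver $Q(D)$ has a vertex $\bullet$ for each node of $D$, and a vertex $\oplus$ or $\ominus$ for each bounded region, according to the sign of $f_t$. Each edge separating two bounded regions gives an arrow $\oplus\to\ominus$. Each corner of a bounded region gives an arrow $\ominus\to\bullet$ or $\bullet\to\oplus$.

**Conjecture 1.2** ([FPST22, Conjecture 5.5]). *For two real morsifications of real plane curve singularities, the following are equivalent:*

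1. *the singularities have the same complex topological type;*
2. *the quivers are mutation equivalent.*

The conjecture is proved in [FPST22] for simple singularities. The implication (1)⇒(2) is proved there under two assumptions. The first is that both divides are *malleable*: triangle moves turn them into *scannable* divides, that is, wiring diagrams with U-turns only at the two ends. The second is that the resulting braids are related by a positive isotopy. More recently, Casals [Ca26] proved (2)⇒(1) for irreducible singularities with malleable divides.

We prove (1)⇒(2) with no assumptions. A generic linear projection presents the link of $C$ as a closed positive braid, whose conjugacy class depends only on the topological type (see Section 3). Recall that the *brick quiver* $Q(\beta)$ of a positive word $\beta$ has a vertex for each pair of consecutive occurrences of a generator. A single arrow joins two such pairs if they are successive pairs of the same generator, or interlaced pairs of adjacent generators.

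**Theorem 1.3.** *Let $D$ be the divide of any real morsification of a real singularity $C$, and let $\beta$ be a positive word in the conjugacy class of the braid of $C$. Then $Q(D)$ is mutation equivalent to $Q(\beta)$. In particular, the implication (1)⇒(2) of Conjecture 1.2 holds.*

Our setting resembles the treatment of strongly invertible Legendrian links by Collari and Lisca [CL23]. They split a symmetric link into a half and its image under the involution, analyze the half, and recover a symmetric front by reflection. A divide is such a half. Indeed, if $D$ is drawn in the unit disc, its link
$$L(D)=\{(p,u)\;:\;p\in D,\ u\text{ tangent to }D\text{ at }p,\ |p|^2+|u|^2=1\}\subset S^3$$
is preserved by $(p,u)\mapsto(p,-u)$, and the ends of $D$ lie on the axis. Turning $u$ through a right angle gives the conormal lift of $D$; see [STWZ19, Ca22] for this Legendrian point of view. By a theorem of A'Campo ([AC99], see [FPST22, §7]), $L(D)$ is isotopic to the link of $C$.

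Comparing the symmetric link with its half gives the following result, which replaces the malleability assumption.

**Theorem 1.4.** *Let $C$ have multiplicity $m$, and let $x$ be a generic real linear coordinate, as in Section 2. Then all vertical tangents of $C_t$ are real. Moreover, some vertical line meets $D$ in $m$ points, and has all local minima of $x|_D$ on its left and all local maxima on its right.*

**Remark 1.5.** Theorem 1.4 does not say that $D$ is scannable, because the two strands surrounding a maximum may cross further to the right. Also, different real forms of a singularity give different involutions, so their symmetric fronts cannot in general be compared by equivariant moves like those of [CL23]. We therefore attach a cluster torus to the symmetric front and follow it through moves that break the symmetry.

Here is the plan. Section 2 proves Theorem 1.4, and Section 3 constructs the symmetric front. Section 4 produces a family of cluster tori that is stable under the moves we need. Section 5 proves Theorem 1.3. Section 6 gives consequences and says what remains open.

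## 2. Existence of a totally real vertical line

Let $r$ be the number of real branches of $C$, let $\mu$ be its Milnor number, and let $\nu$ be the number of nodes of $D$. We use the following standard facts [FPST22, §§1–4]. The divide is connected and has $2r$ ends, its bounded regions are discs, and $Q(D)$ is connected with $\mu=2\nu-r+1$ vertices.

Choose real linear coordinates $(x,y)$ such that the line $x=0$ is not tangent to $C$. In a small bidisc, $C$ is an $m$-sheeted cover of $\{|x|\le\rho\}$, branched only over $0$. Fix a small $t>0$. Then $C_t$ is also $m$-sheeted, it has the same boundary braid, and the ends of $D$ lie on the lines $x=\pm\rho$. After a slight rotation, we may assume that the vertical tangencies of $D$ are simple and away from the nodes, and that these tangencies and the nodes have distinct abscissae. We call the tangencies *minima* and *maxima*.

The Milnor fibre has Euler characteristic $1-\mu$, so the normalization of $C_t$ has Euler characteristic $1-\mu+2\nu=r$. By the Riemann–Hurwitz formula,
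$$x\text{ has }m-r\text{ ramification points on the normalization, counted with multiplicity.}\tag{2.1}$$

**Lemma 2.1.** *If $m\ge3$, the exterior of the link $L$ of $C$ contains no essential surface with nonempty meridional boundary.*

*Proof.* Let $\mathcal G$ be the dual tree of the minimal embedded resolution, with an arrow for each branch. The exterior of $L$ is irreducible. Incompressible tori cut it into Seifert pieces, one for each vertex of valence at least three, arrows included [EN85]. A meridian of $L$ is never a fibre of the adjacent piece, because the strings of $\mathcal G$ have nonzero determinant.

Suppose that $\Sigma$ is a surface as in the statement, meeting the tori minimally. Its intersection with each piece is essential, hence isotopic in that piece to a horizontal or a vertical surface [Wa67]. We count the empty surface as vertical. A piece meeting $\partial\Sigma$ must be horizontal.

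Let $E$ be a component of the union of the horizontal pieces. In each of its pieces the fibres orient $\Sigma$, and $\Sigma$ meets every boundary torus in coherently oriented parallel curves. Since $\mathcal G$ is a tree, we can reverse these orientations piece by piece so that they agree across the tori. Now fill each boundary torus of $E$ along the slope of $\Sigma$. The resulting closed manifold contains a closed oriented surface having nonzero intersection number with a fibre. Thus it has $b_1>0$.

On the other hand, each filling slope is a meridian of $L$ or the fibre of an adjacent vertical piece. So the closed manifold bounds the plumbing on a subtree of $\mathcal G$, namely a component of what remains after deleting the arrows and the vertices of the vertical pieces. This subtree is negative definite, so $b_1=0$, a contradiction. ∎

Recall that the *width* of a link in Morse position is the sum of its numbers of intersections with level spheres, one between each two consecutive critical values. A position with $b$ maxima has width at most $2b^2$. Equality holds exactly for a *bridge position*, in which all maxima lie above all minima. A position of least width is *thin*. If a link is in thin position but not in bridge position, its exterior contains an essential meridional planar surface [Th97, Wu04].

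*Proof of Theorem 1.4.* For a generic abscissa $x$, let $n(x)$ be the number of points of $D$ over $x$. It suffices to find $x_0$ with $n(x_0)=m$. Indeed, there are then at least $(m-n(-\rho))/2$ minima to the left of $x_0$ and at least $(m-n(\rho))/2$ maxima to its right. As $n(-\rho)+n(\rho)=2r$, these exhaust the ramification points counted in (2.1).

If $m=2$, then $n$ is even and not identically zero, so we are done. Let $m\ge3$. Place $D$ near the centre of the unit disc and prolong its ends horizontally. Use $x$ as a height function on $S^3$. Each vertical tangency of $D$ gives two critical points on $L(D)$, and each end gives one. By (2.1), $L(D)$ has at most $(m-r)+r=m$ maxima. We perturb slightly to separate the critical values.

By Schubert's formulas for torus knots and cables [Sc54], the bridge number of the knot of a branch equals its multiplicity. Hence every Morse position of $L$ has at least $m$ maxima. By Lemma 2.1 a thin position of $L$ is a bridge position, so every position has width at least $2m^2$. It follows that $L(D)$ is in bridge position with exactly $m$ maxima. Some level sphere therefore meets it in $2m$ points, which means that $n(x_0)=m$ for some $x_0$. ∎

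## 3. The symmetric front of a divide

We read braid words from left to right. The generator $\sigma_i$ is the counterclockwise exchange, $\Delta_n$ is the half twist on $n$ strands, and $\Delta=\Delta_m$.

The *braid of $C$* is traced by the $m$ roots over the circle $|x|=\rho$. The difference of two Puiseux roots is asymptotic to $cx^e$ with $e\ge1$, so its argument increases along the circle when $\rho$ is small. Hence the braid is represented by a positive word. Its closure together with its axis is the link of $C\cup\{x=0\}$. The topological type of this germ is determined by that of $C$, since the line meets each branch with intersection number equal to the multiplicity of the branch. So the conjugacy class of the braid depends only on the topological type of $C$ [Mo78]. Fix a positive word $\beta$ in this class. Every generator occurs in $\beta$, because $L$ is not split.

For a word $w$ on $n$ strands, let $w^*$ be obtained by reversing $w$ and replacing each $\sigma_j$ with $\sigma_{n-j}$. Let $w^+$ be obtained by raising all indices by one. Put
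$$u_i=(\sigma_{i-1}\cdots\sigma_1)(\sigma_{i+1}\cdots\sigma_{n-1}).$$
Then
$$\Delta_n=u_i\,\Delta_{n-2}^+\,u_i^*\,\sigma_{n-i},\tag{3.1}$$
because every two strands cross exactly once on the right-hand side.

Fix $x_0$ as in Theorem 1.4. A *half diagram* $P$ is the part of $D$ to the right of a generic vertical line $x=x_1\ge x_0$. Number its $n$ initial strands from the bottom. We write $P=\mathsf x_iP'$ if it begins with a node of the strands $i,i+1$, and $P=\mathsf c_iP'$ if it begins with a maximum joining them.

**Definition 3.1.** Define positive words recursively by $g(P)=\Delta_n$ if $P$ has no nodes or maxima, and
$$g(\mathsf x_iP')=\sigma_i\,g(P')\,\sigma_{n-i},\qquad g(\mathsf c_iP')=\sigma_i\,u_i\,g(P')^+\,u_i^*\,\sigma_{n-i}.\tag{3.2}$$
Let $P_+$ be the part of $D$ to the right of $x_0$, and let $P_-$ be the part to the left, rotated by $\pi$. Set $g(D)=g(P_+)\,g(P_-)$.

Each $g(P)$ consists of a word read from $P$, a half twist, and the mirror image of that word. The closure of $g(D)$, drawn in an annulus, is our symmetric front. The next proposition extends the palindromic rule of Couture and Perron for scannable divides [CP00]. Its proof uses the braid of a real pencil of lines, as in [Or99].

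**Proposition 3.2.** *The braid $g(D)$ is conjugate to $\beta\Delta^2$. The word $\beta$ has length $l=\mu+m-1$.*

*Proof.* By Theorem 1.4, all singular fibres of $x$ on $C_t$ lie over the real segment. Follow the segment from $x_0$ to $\rho$, passing just below the singular values, and return passing just above them.

There are no minima to the right of $x_0$, so a conjugate pair of roots created at a maximum never returns to the real line. By an isotopy of the $y$-plane that commutes with conjugation and depends only on $\operatorname{Re}x$, we can move each such pair far away vertically and keep it there, beyond all pairs created later. This does not change the braid. Let $\beta(P)$ be the braid traced, over the part of the loop belonging to $P$, by the $n$ roots that are real where $P$ begins.

Passing a node exchanges two roots counterclockwise, so $\beta(\mathsf x_iP')=\sigma_i\beta(P')\sigma_i$. Passing a maximum rotates two roots counterclockwise by a quarter turn, on the way out and again on the way back. If we continue the first quarter turn by another one along a large circle, these roots reach the two ends of the real line, and the resulting motion is $\sigma_iu_i$. Hence
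$$\beta(\mathsf c_iP')=\sigma_iu_i\,\beta(P')^+\,(\sigma_iu_i)^{-1}\sigma_i=\sigma_iu_i\,\beta(P')^+\,u_i^{-1}.$$
By (3.1) and induction, $g(P)=\beta(P)\Delta_n$.

The substitution $(x,y)\mapsto(-x,-y)$ turns the left part of $D$ into $P_-$ and conjugates braids by $\Delta$. So the boundary braid is conjugate to $\beta(P_+)\,\Delta\beta(P_-)\Delta^{-1}$, whose product with $\Delta^2$ is $g(D)$. Its exponent sum is $2\nu+m-r=\mu+m-1$. ∎

Call two positive words *cyclically equivalent* if they are related by braid relations and cyclic rotations. The following is a standard argument from Garside theory, cf. [EM94].

**Lemma 3.3.** *The words $g(D)$ and $\beta\Delta^2$ are cyclically equivalent.*

*Proof.* Order the braid group by setting $v\le w$ if $v^{-1}w$ is positive. This order is a left-invariant lattice, and positive words for the same braid are related by braid relations. Write $g=g(D)$, choose $w$ with $w^{-1}gw=\beta\Delta^2$, and put $v_k=1\vee w\Delta^k$. Since $1\le g$ and $w\Delta^{k+1}\le gw\Delta^k$, we have $v_k\le v_{k+1}\le gv_k$. Thus $v_k^{-1}gv_k$ and $v_{k+1}^{-1}gv_{k+1}$ are the products, in the two orders, of the positive braids $v_k^{-1}v_{k+1}$ and $v_{k+1}^{-1}gv_k$. Finally, $v_k=1$ for $k\ll0$ and $v_k=w\Delta^k$ for $k\gg0$, and $\Delta^2$ is central. ∎

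## 4. Ladders and cluster tori

For a positive word $g=\sigma_{i_1}\cdots\sigma_{i_N}$, let $M(g)$ be the variety of $N$-periodic sequences of complete flags $F^j$ in $\mathbb C^m$ such that $F^{j-1}$ and $F^j$ differ exactly in dimension $i_j$. The flags along a reduced subword are determined by the two at its ends. Hence rotations and braid relations induce $GL_m$-equivariant isomorphisms of these varieties. Fix a chain of such moves from $\beta\Delta^2$ to $g(D)$, and use it to identify all the varieties along the chain with $M=M(\beta\Delta^2)$.

Let $E_+$ and $E_-$ be the two standard opposite flags, and let $T$ be the diagonal torus. A point of $M$ is a chain $F^0,\dots,F^l$ along $\beta$ together with a flag opposite to both $F^0$ and $F^l$. Therefore
$$M=GL_m\times_TX,$$
where $X$ is the variety of chains with $F^0=E_+$ and $F^l$ opposite to $E_-$. This is the complement of a hypersurface in $\mathbb C^l$. So $\mathcal O(X)$ is factorial, and $M$ is smooth and irreducible of dimension $l+2\kappa$, where $\kappa=\binom m2$.

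We use the following results.

**Theorem 4.1** ([SW21], see also [CGG+25]; [GLS13] for the last sentence). *The ring $\mathcal O(X)$ is a cluster algebra with $m-1$ inverted frozen variables. It has a seed whose mutable part is $Q(\beta)$ and whose torus is the set where all of $F^0,\dots,F^l$ are opposite to $E_-$. Its mutable cluster variables are irreducible and pairwise non-associate, and its units are the scalar multiples of Laurent monomials in the frozen variables.*

Every seed thus has $l-(m-1)=\mu$ mutable variables. They are prime, and the torus of the seed is the complement of their zero sets.

A *chord* of $g$ is a pair of integers $(j,k)$ with $0\le k-j\le N$. A *ladder* is a sequence of $N+1$ chords that starts with some $(j,j)$, and in which each step either lowers the first entry or raises the second by one. It is a *fan* if the first entry never changes. A ladder divides $M$ into *strata*, according to the relative positions of $F^j$ and $F^k$ along its chords. These are cyclic versions of Deodhar's strata [De85], whose open members underlie the cluster structures on braid varieties in [GLSS22].

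**Lemma 4.2.** *The nonempty strata of a ladder are irreducible. Exactly one of them, $U$, is open, and $U\cap X$ is an algebraic torus.*

*Proof.* Fix the starting flag and choose the others in the order given by the ladder. Each new flag varies in a projective line through its neighbour, with the neighbour removed. All points of this line but one have the same position relative to the flag at the other end of the chord, and the exceptional point has a shorter position. So a step does one of three things:

- it raises the length of the relative position, with a $\mathbb C$ of choices;
- it lowers the length, with one choice;
- it keeps the position, with a $\mathbb C^*$ of choices.

The resulting bundles are trivial, since inductively their bases are affine with trivial Picard group. Thus the part $Y$ of a nonempty stratum having the given starting flag is $(\mathbb C^*)^p\times\mathbb C^{p'}$. The first and last relative positions are trivial, so $p+2p'=N=l+2\kappa$. The stratum is a $Y$-bundle over the flag variety, hence irreducible.

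As $M$ is irreducible, exactly one stratum $U$ is open. For it $p+p'=l+\kappa$, so $p=l$ and $p'=\kappa$. Consider the pairs $(h,\xi)\in GL_m\times(U\cap X)$ with $h\xi\in Y$. They form a principal $T$-bundle over $Y$. They also form the restriction to $U\cap X$ of a principal bundle over $X$ for a Borel subgroup. Both $X$ and $Y$ are affine with trivial Picard group, so these bundles are trivial, and
$$(U\cap X)\times T\times\mathbb C^\kappa\cong(\mathbb C^*)^{l+m}\times\mathbb C^\kappa.$$

Hence $W=(U\cap X)\times T$ is affine, and $\mathcal O(W)$ contains the Laurent ring generated by the units of the right-hand side. That ring has transcendence degree $\dim W$ and is algebraically closed in the coordinate ring of the right-hand side. So it equals $\mathcal O(W)$. It follows that the units of $U\cap X$, taken up to scalars, form a basis of $\mathcal O(U\cap X)$. This means that $U\cap X$ is a torus. ∎

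**Lemma 4.3.** *Let $U_0\subset X$ be a cluster torus and let $U_1\subset X$ be an open subset isomorphic to a torus. If $U_1\setminus U_0$ is irreducible or empty, then $U_1$ is a cluster torus.*

*Proof.* Since $U_1$ is affine, its complement is the zero set of a product of distinct primes. These primes and the frozen variables form a basis of the units of $U_1$ modulo scalars. So there are $\mu$ of them, and $\mathcal O(U_1)$ is the Laurent ring on this basis.

By hypothesis, all mutable variables of $U_0$ except possibly one, $z$, are among these primes. Thus $\mathcal O(U_1)=\mathcal R[\zeta^{\pm1}]$, where $\zeta$ is the remaining prime and $\mathcal R$ is the Laurent ring in the variables of the seed other than $z$.

Let $z'$ be the mutation of $z$. Both $z$ and $z'$ lie in $\mathcal R[\zeta^{\pm1}]$, and their product lies in $\mathcal R$. Therefore $z=a\zeta^e$ and $z'=a'\zeta^{-e}$ with $a,a'\in\mathcal R$. We have $e=\pm1$, because $z$ generates the function field over the fraction field of $\mathcal R$.

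If $e=1$, the Laurent property gives $\zeta=a^{-1}z\in\mathcal R[z^{\pm1}]$. So $a$ is a unit and $U_1=U_0$. If $e=-1$, the same argument with $z'$ shows that $U_1$ is the adjacent cluster torus. ∎

**Proposition 4.4.** *The open stratum of every ladder for $g(D)$ meets $X$ in a cluster torus.*

*Proof.* We prove this for all words in the chosen chain. It holds for the fan of $\beta\Delta^2$ based at the flag between the two half twists, by Theorem 4.1. Consider the following changes.

(a) *Interchange two consecutive steps of a ladder.* Only one chord changes. Given the relative position on the preceding chord, there are at most two possibilities on this one.

(b) *Apply a braid relation to a fan whose base is not interior to the subword involved.* Only the chords ending inside the subword change. Their relative positions are determined by the set of letters at which the position changes, and the product of these letters is determined by the positions at the two ends. The word $s_is_{i\pm1}s_i$ has at most two subwords with any given product, and a commuting pair has at most one.

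In both cases, let $U_0$ and $U_1$ be the old and new open strata. The set where the common chords have their generic positions contains $U_0$ and $U_1$, and consists of at most two old strata. So $U_1\setminus U_0$ is empty or open in a single stratum, hence irreducible. The same holds after intersecting with $X$, because $T$ is connected. By Lemmas 4.2 and 4.3, the assertion passes from $U_0$ to $U_1$.

(c) *Perform the first or the last step at the other end of the chord.* This changes only a chord whose two flags are always equal, so the strata are unchanged.

Using (a) to bring the steps that lower the first entry to the front, and (c) to convert them, we can turn any ladder into a fan. Next, start with the fan based at $j$. Convert its first step by (c), move that step to the end by (a), and convert it again. The result is the fan based at $j+1$. Hence all ladders of one word are connected by (a) and (c), and (b) connects consecutive words of the chain. ∎

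## 5. The proof of Theorem 1.3

If $\mu=1$, both quivers have one vertex. So assume $\mu\ge2$, in which case $D$ has a node. We construct a ladder adapted to the symmetry of $g(D)$ and compute the quiver of its cluster torus.

First we turn $D$ into a graph $\Gamma$ made of horizontal strands and vertical rungs. At a given abscissa, *row $i$* is the gap between the strands $i$ and $i+1$. Rows $0$ and $n$ lie below and above all $n$ strands. Replace each node in row $i$ by two rungs in that row, an *$F$-rung* and a *$G$-rung*, which bound a square. Replace each maximum by an $F$-rung and each minimum by a $G$-rung.

The bounded faces of $\Gamma$ correspond to the vertices of $Q(D)$. Since $f_t$ changes sign across $D$, the two sides of a rung belong to different faces, and so do two adjacent rows.

In each square, colour white the lower end of the $F$-rung and the upper end of the $G$-rung. Colour the other two vertices black. Choose the order of the two rungs so that a vertex is black exactly when $f_t>0$ on the left of the edge of $D$ leaving it. Disregarding the corners at maxima and minima, every edge of a bounded face then has one end of each colour.

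Across each edge between bounded faces, draw an arrow having the black end on its right. These arrows form $Q(D)$ or its opposite, as in [FPST22, §6]. Let $(q_{SR})$ be their skew-symmetric matrix.

In (3.2), assign the first letter $\sigma_i$ to the $F$-rung. For a node, assign the last letter $\sigma_{n-i}$ to the $G$-rung. A vertical line to the right of $x_0$ that misses the rungs then determines a subword of $g(P_+)$, produced by the part of $\Gamma$ on its right.

If the line meets $n$ strands, this subword involves only the middle $n$ strands of the braid. Its flags share all subspaces of dimension at most $(m-n)/2$ or at least $(m+n)/2$. We regard them as flags in the resulting $n$-dimensional subquotient $V$. Let $F$ and $G$ be the first and last of them, with subscripts denoting dimension.

To the left of $x_0$ we use the same conventions, after rotating the picture by $\pi$ and exchanging the letters $F$ and $G$. The two conventions agree at $x_0$.

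The chords joining $F$ to $G$ are nested. Complete them to a ladder that runs from the middle of $g(P_+)$ to the middle of $g(P_-)$. At each maximum or minimum, include the chord obtained by crossing only the letter of the rung.

A rung of a node in row $i$ changes only $F_i$, or only $G_{n-i}$, according to its type. At a maximum in row $i$, the rung changes $F_i$ to $F'_i$, giving a flag $F'$. The flags along $u_i$ and $u_i^*\sigma_{n-i}$ then amount to a line $K$ and a hyperplane $H$ in $V$ such that
$$\begin{aligned}&K\subset F'_i\cap G_{n-i+1},&&K\not\subset F_{i-1},&&K\not\subset G_{n-i},\\&H\supset F'_i+G_{n-i-1},&&H\not\supset F_{i+1},&&H\not\supset G_{n-i}.\end{aligned}\tag{5.1}$$
Indeed, $u_i$ leads from $F'$ to the flag with subspaces $F'_j+K$ for $j<i$ and $F'_j\cap H$ for $j>i$. The word $u_i^*\sigma_{n-i}$, read backwards, first replaces $G_{n-i}$ with $G_{n-i-1}+K$ and then acts in the same way. The flags $\bar F,\bar G$ to the right of the maximum are those induced by $F',G$ on $\bar V=H/K$.

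Let $d_j=\det(F_j\oplus G_{n-j}\to V)$, a section of a line bundle on $M$, and define $\bar d_j$ similarly. By (5.1), up to nowhere vanishing factors,
$$d_j=\bar d_j\ \ (j\le i-1),\qquad d_j=\bar d_{j-2}\ \ (j\ge i+1),\qquad d_i(F',G)=\bar d_{i-1}.\tag{5.2}$$
Hence the zero scheme of $d_j$ depends only on the face $R$ containing row $j$. Call it $A_R$. It is empty if $R$ is unbounded, since $d_0$ and $d_n$ never vanish and $F,G$ are opposite at the two ends of the picture. Put $U=M\setminus\bigcup_RA_R$.

**Lemma 5.1.** *The set $U$ is nonempty. For each bounded face $R$, some point of $M$ lies on $A_R$ and on no other $A_S$.*

*Proof.* We construct flags so that $d_j$ vanishes exactly in the rows belonging to $R$. The same construction with $R$ empty proves the first claim. Start from opposite flags at the right end and move left.

At an $F$-rung of a node, $F_i$ varies in a pencil, and only $d_i$ changes. On this pencil $d_i$ has exactly one zero, provided that $F_{i-1}\cap G_{n-i}=0$ and $F_{i+1}+G_{n-i}=V$. These conditions hold if $d_i\ne0$ or if $d_{i-1}d_{i+1}\ne0$. One of these alternatives always occurs, because $R$ does not contain adjacent rows. At most one side of the rung belongs to $R$, so we can choose the new $F_i$ as required. The same applies to a $G$-rung.

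At a maximum with $\bar d_{i-1}\ne0$, choose any data satisfying (5.1) and treat the rung as above.

If instead $\bar d_{i-1}=0$, then $\bar d_{i-2}\ne0$, so $\bar F_{i-1}\cap\bar G_{n-i-1}$ is a line. Lift these two subspaces to subspaces $F_{i-1},G_{n-i-1}\subset H$ that meet trivially. Their sum $H_0$ is a hyperplane of $H$ containing $K$. Choose $v,w\notin H$ spanning $V/H_0$, and set
$$F'_i=F_{i-1}+K,\qquad F_i=F_{i-1}+\langle v\rangle,\qquad F_{i+1}=F_i+K,\qquad G_{n-i}=G_{n-i-1}+\langle w\rangle.$$
The other subspaces are then determined by $\bar F$ and $\bar G$. We get $d_i\ne0$, and (5.2) gives the required behaviour in all other rows.

Do the same from the left end. At $x_0$ we obtain two pairs of flags, for both of which $d_j$ vanishes exactly when $j$ lies in a set $I$ with no consecutive elements. Such pairs form a single $GL_m$-orbit, because $\prod_{j\in I}s_j$ is the only permutation with support $I$. So the two halves can be glued. ∎

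On $U$, the flags $F$ and $G$ are opposite in $V$ for every vertical line. By (3.1), the remaining chords of the ladder arise by adding letters that raise the length, so their relative positions are forced. Hence $U$ is the open stratum, and $U\cap X$ is a cluster torus by Proposition 4.4.

In particular, $M\setminus U$ has exactly $\mu$ irreducible components. There are also $\mu$ bounded faces. By Lemma 5.1, we can therefore label the components as $Z_R$ in such a way that
$$A_R=c_RZ_R,\qquad c_R\ge1.$$
Let $z_R$ be the cluster variable vanishing on $Z_R\cap X$. Let $(b_{SR})$ be the mutable part of the exchange matrix of this seed, and let $\hat y_R$ be the ratio of the two monomials in the exchange relation of $z_R$. Then
$$\operatorname{ord}_{Z_S}\hat y_R=b_{SR},\qquad \hat y_R=-1\ \text{ along }Z_R.\tag{5.3}$$
Being a unit on $U\cap X$, the function $\hat y_R$ is a $T$-eigenvector, and the second equality forces its weight to be zero. We regard it as a $GL_m$-invariant unit on $U$.

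A point of $U$ determines a rank one local system on $\Gamma$, as follows. The $j$-th strand carries the line $\Lambda_j=F_j\cap G_{n+1-j}$. An $F$-rung in row $i$ replaces $\Lambda_i$ with a third line $\Lambda_i'$ of the plane $\Lambda_i\oplus\Lambda_{i+1}$, and keeps the other lines. We identify $v'=v+w\in\Lambda'_i$ with $v\in\Lambda_i$ and with $w\in\Lambda_{i+1}$. The rule for $G$-rungs is symmetric. At a maximum, the lines of the surviving strands project isomorphically to the corresponding lines of $\bar V$, and likewise at a minimum.

Let $h_R$ be the counterclockwise holonomy around $R$. It is an invariant unit on $U$.

**Lemma 5.2.** *Up to a sign independent of $R$ and $S$, we have $\operatorname{ord}_{Z_S}h_R=c_Sq_{SR}$.*

*Proof.* Fix a component $Z$ of $M\setminus U$, and let $a(S)$ be its multiplicity in $A_S$. Work over the local ring of $Z$, and let each subspace stand for a generator of its determinant. For a rational section $v$ of $\Lambda_j$, put
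$$\theta(v)=\operatorname{ord}_Z(F_{j-1}\wedge v\wedge G_{n-j}).$$
This is unaffected by rungs that do not touch the $j$-th strand. By (5.1), it is also unaffected by the passage to $\bar V$.

Consider an $F$-rung in row $i$, with faces $S$, $S'$ and $S''$ to its left, to its right and above it. Write $v'=v+w$ as before. Since $w\in G_{n-i}$, we have $\theta(v')=\theta(v)$. Let $p$ and $p'$ be the orders of $F_{i-1}\wedge v$ and $F_{i-1}\wedge v'$ as multiples of $F_i$ and $F_i'$. Then
$$\theta(v)=p+a(S)=p'+a(S').$$
Since $F_i\ne F_i'$ everywhere on $M$, the product $F_{i-1}\wedge v\wedge w=F_{i-1}\wedge v\wedge v'$ has order $p+p'$ as a multiple of $F_{i+1}$. So the values of $\theta(w)$ on the left and on the right of the rung are
$$p'+a(S'')=\theta(v)+a(S'')-a(S')\quad\text{and}\quad p+a(S'')=\theta(v)+a(S'')-a(S).$$

Give the rung itself the value $\theta(v)$. For a flat section, $\theta$ then takes the same value on the three edges at a white vertex. At a black vertex, the sum of $\theta$ on an edge and $a$ on the opposite face is the same for all three edges. At a maximum we have $S'=S''$, so $\theta$ does not jump. The $G$-rungs are symmetric.

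Now go around $R$, and write $R_e$ for the face across an edge $e$. Passing from $e$ to $e'$ at a black corner changes $\theta$ by $a(R_{e'})-a(R_e)$. The total change is $\sum_e\pm a(R_e)$, with the plus sign when $e$ starts at a black vertex. Up to a global sign this is $\sum_Sq_{SR}\,a(S)$, which proves the lemma. ∎

**Lemma 5.3.** *The function $\hat y_R$ is a scalar multiple of $h_R^{\pm1}$.*

*Proof.* An element of $GL_m$ fixing a point of $U$ acts on its local system. Since $\Gamma$ is connected, the element is a scalar. So the $T$-orbits in the torus $U\cap X$ have dimension $m-1$. Hence the lattice $\mathcal N$ of invariant units on $U$, modulo scalars, has rank $l-(m-1)=\mu$.

For each bounded face $S$, choose a vertical line meeting $S$, say in row $i$. Off $A_S$ we have $V=F_i\oplus G_{n-i}$. The map that is multiplication by $s\in\mathbb C^*$ on $F_i$ and the identity on $G_{n-i}$ preserves both $F$ and $G$. Apply it to all flags of the subword determined by the line, and leave the other flags unchanged. This defines an action $\phi_S$ of $\mathbb C^*$ on $M\setminus A_S$ that commutes with $GL_m$ and preserves $U$.

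The action changes the local system by cutting along the line and regluing the first $i$ strands with the factor $s^{\pm1}$. So it multiplies $h_S$ by $s^{\pm1}$ and fixes the other $h_R$. Since $\mathcal N$ has rank $\mu$, the $h_R$ form a basis of it.

If $S\ne R$, the action $\phi_S$ preserves the nonempty set $Z_R\setminus A_S$, along which $\hat y_R=-1$. Thus $\hat y_R$ has weight zero for $\phi_S$. It follows that $\hat y_R$ is a scalar multiple of a power of $h_R$. The exponent is nonzero, because a monomial taking the value $-1$ is not constant.

It remains to see that $\hat y_R$ is not a proper power. Suppose that $\hat y_R=(m_1/m_2)^k$, with $k\ge2$ and $m_1,m_2$ coprime monomials in the other variables of the seed. Then $m_1/m_2$ equals a constant $\omega$ along $Z_R$, so $z_R$ divides $m_1-\omega m_2$ in $\mathcal O(X)$. The quotient is
$$z_R'\,\frac{m_1-\omega m_2}{m_1^k+m_2^k},$$
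which is not a Laurent polynomial in the adjacent cluster. This is a contradiction. ∎

*Proof of Theorem 1.3.* By (5.3) and Lemmas 5.2 and 5.3,
$$b_{SR}=\varepsilon_R\,c_S\,q_{SR},\qquad\varepsilon_R=\pm1.$$
Both matrices are skew-symmetric, so $\varepsilon_Rc_S=\varepsilon_Sc_R$ whenever $q_{SR}\ne0$. Since $Q(D)$ is connected, $(b_{SR})=\pm c\,(q_{SR})$ for a single positive integer $c$.

The matrix $(b_{SR})$ is nonzero and mutation equivalent to the matrix of $Q(\beta)$, whose entries are $0$ or $\pm1$. Mutation preserves the greatest common divisor of the entries, so $c=1$. Hence $Q(D)$ or its opposite is mutation equivalent to $Q(\beta)$.

Finally, mutate $Q(D)$ at all its nodes, which are pairwise non-adjacent. This reverses the arrows at the nodes. It also adds two arrows $\ominus\to\oplus$ for each edge separating bounded regions, one for each end of the edge. The result is the opposite quiver. So $Q(D)$ itself is mutation equivalent to $Q(\beta)$. The same word $\beta$ serves for all singularities of the given topological type, and the theorem follows. ∎

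## 6. Consequences and open questions

For $x^b+y^a$ with $2\le a\le b$, we may take $\beta=(\sigma_1\cdots\sigma_{a-1})^b$. Its brick quiver is the triangulated $(a-1)\times(b-1)$ grid, the mutable part of a standard seed of the Grassmannian [Sc06].

**Corollary 6.1.** *Every real morsification of every real form of $x^b+y^a$ has the cluster type of $\mathrm{Gr}(a,a+b)$.*

Theorem 1.3 also lets one replace a morsification by any other of the same complex type. Combining it with [Ca26] gives the following.

**Corollary 6.2.** *Suppose that each of two irreducible singularities has some real morsification with a malleable divide. Then Conjecture 1.2 holds for all their real morsifications.*

We do not prove the implication (2)⇒(1) beyond this case. Nor do we prove that every divide of a morsification is malleable, or that the corresponding plabic graphs are related by local moves, as conjectured in [FPST22]. The intermediate tori in Proposition 4.4 need not come from plabic graphs. By Theorem 1.4, the malleability conjecture reduces to moving, by triangle moves, all maxima to the right end of the divide and all minima to the left end.
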